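\documentclass[11pt,leqno]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{thh}{Theorem}[section]
\newtheorem{df}[thh]{Definition}
\newtheorem{lem}[thh]{Lemma}
\newtheorem{cor}[thh]{Corollary}
\newtheorem{prop}[thh]{Proposition}

\newcommand{\dem}{{\em Proof: }}
\newcommand{\qed}{\begin{flushright}$\blacksquare$\end{flushright}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vt}{\vartheta}
\newcommand{\ind}{\,{\rm ind}}
\newcommand{\id}{{\rm id}}

\title{The equivariant embedding problem \\ for lines in affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a nontrivial finite group act linearly on $\C^3$, and consider the embedded
affine lines on which it acts by a given faithful character. We prove that all of
them can be straightened equivariantly if and only if the group contains a
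reflection. For an involution, we give an explicit family of lines of degree five
which are all rectifiable, but which fall into continuum many equivariant
classes. As an application, we obtain continuum many actions of
$\Z/2\Z\times\C^*$ on $\C^4$ which extend one linear action of $\C^*$.
\end{abstract}

\section{Introduction}

We work over $\C$, and all automorphisms are polynomial. A {\em line} in $\C^n$
is a closed polynomial embedding $\gamma:\C\to\C^n$. It is {\em rectifiable} if
some automorphism takes its image to a coordinate axis. In the plane, both
automorphisms and lines are governed by their leading terms: one of the two is
proportional to a power of the other, and an elementary automorphism lowers the
degree. For lines this is the theorem of Abhyankar, Moh and Suzuki
\cite{AM,Suz}. For automorphisms it is the theorem of Jung and van der Kulk,
which Bonnet and V\'en\'ereau \cite{BV} recover from general properties of the
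relations between leading terms.

This reduction respects symmetry. If a diagonal cyclic group preserves a plane
line, then each elementary step commutes with the group, so the line can be
straightened equivariantly (see also \cite{AZ}). We ask what remains of this in
dimension three.

\begin{df}
Let $\zeta$ be a primitive $d$-th root of unity, with $d\geq 2$, and let
$\vt\in GL_3(\C)$ have order $d$. A {\em $\vt$-line} is a line $\gamma$ in $\C^3$
such that $\gamma(0)=0$ and $\gamma(\zeta s)=\vt\gamma(s)$. Two $\vt$-lines are
{\em $\vt$-equivalent} if an automorphism commuting with $\vt$ takes the image of
one to the image of the other.
\end{df}
Up to translations, this covers every finite linear group acting faithfully on
a line, since such a group is cyclic. As $\gamma'(0)$ is an eigenvector of
$\vt$, we may and do choose the coordinates $x,y,z$ so that
$$
\vt(x,y,z)=(\zeta x,\zeta^k y,\zeta^l z).
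$$
The $x$-axis is then a $\vt$-line. The group generated by $\vt$ contains a
reflection, i.e. a nontrivial element fixing a plane pointwise, exactly when
$\gcd(k,l,d)>1$. Our first result settles the equivariant problem for every
such group.

\begin{thh}\label{first}
Every $\vt$-line is $\vt$-equivalent to the $x$-axis if and only if
$\gcd(k,l,d)>1$.
\end{thh}
The second one shows that the obstruction may come from the symmetry alone. A
linear involution and a rectifiable line which it preserves need not be linear
in any common system of coordinates.

\begin{thh}\label{second}
Let $\vt(x,y,z)=(-x,y,-z)$. For $b,c\in\C$ with $(b^3-b)\,c\,(c-b^3+b)\neq 0$,
set
$$
\gamma_{b,c}(s)=\bigl(s^3-s,\;\; bs^4+(c-b)s^2,\;\; s^5-s^3+bcs\bigr).
$$
\begin{description}
\item[{\rm (i)}] Every $\gamma_{b,c}$ is a rectifiable $\vt$-line.
\item[{\rm (ii)}] If $b,c$ are algebraically independent over $\Q$, then
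$\gamma_{b,c}$ is not $\vt$-equivalent to the $x$-axis.
\item[{\rm (iii)}] The $\gamma_{b,c}$ fall into continuum many $\vt$-equivalence
classes.
\end{description}
\end{thh}
So no procedure which commutes with linear symmetries, as the plane reduction
does, can straighten all the rectifiable lines of $\C^3$.

Without a group, lines are rectifiable in $\C^n$ for $n\geq 4$ (see \cite{Kal}).
The case $n=3$ is part of the embedding problem in \cite{Kra}. Families of
examples were rectified in \cite{Cra,BR,Lew}, knots give an obstruction over the
real numbers \cite{Sha}, and \cite{WW} develops a knot theory for such
embeddings; see \cite{ADWW} for a recent account. Our method has two limits. It
needs $d\geq 2$, so it gives no obstruction for the trivial group, and it gives
no counterexample with algebraic coefficients.

The obstruction is an integer attached to a family of $\vt$-lines over a closed
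surface. It is a count of collinear pairs of points, in the spirit of Dax's
invariants for families of smooth embeddings \cite{Dax}. After some
preliminaries in section \ref{facts}, we prove in section \ref{index} that it
vanishes on equivariantly trivial algebraic families, and we compute it near a
double point in section \ref{node}. Theorem \ref{first} follows in section
\ref{pf1}. The rectifications in Theorem \ref{second} come from a commutation
rule for plane automorphisms (sections \ref{rule} and \ref{pf2}). Finally, in
section \ref{pfcor}, Asanuma's Rees algebra construction \cite{Asa} yields:

\begin{cor}\label{thecor}
\begin{description}
\item[{\rm (i)}] The group of automorphisms of $\C^3$ preserving a coordinate
axis contains continuum many pairwise nonconjugate involutions, all of which are
conjugate to $(-x,y,-z)$ in the full automorphism group.
\item[{\rm (ii)}] The linear action of $\C^*$ on $\C^4$ with weights
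$(1,0,-1,-1)$ extends to continuum many pairwise nonisomorphic, nonlinearizable
actions of $\Z/2\Z\times\C^*$.
\end{description}
\end{cor}
For comparison, Schwarz's nonlinearizable actions on $\C^4$ are actions of the
noncommutative group $O_2(\C)$ \cite{Sch}, and the counterexample to cancellation
in \cite{OAI} gives nonlinearizable actions of commutative groups on $\C^5$.

\section{A few preliminary facts}\label{facts}

We write $\gamma(s)=(x(s),y(s),z(s))$ and denote by $|\cdot|$ the standard
hermitian norm, which is preserved by $\vt$. We begin with the easy half of
Theorem \ref{first}.

\begin{lem}\label{reflection}
If $e=\gcd(k,l,d)>1$, then every $\vt$-line is $\vt$-equivalent to the $x$-axis.
\end{lem}
\dem For a primitive $e$-th root of unity $\omega$, we have
$\gamma(\omega s)=(\omega x(s),y(s),z(s))$. Since $\gamma$ is injective, $x(s)$
vanishes only at $0$. Since $y'(0)=z'(0)=0$, this zero is simple. Thus
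$x(s)=as$, and the automorphism $(X,Y-y(X/a),Z-z(X/a))$ commutes with $\vt$ and
straightens $\gamma$.
\qed
From now on we assume that $\gcd(k,l,d)=1$. Every nontrivial power of $\vt$ then
has a fixed space of codimension at least $2$.

\begin{lem}\label{spread}
Let $(\gamma_\beta)_{\beta\in\Omega}$ be an algebraic family of $\vt$-lines over
an irreducible variety $\Omega$, and let $\gamma^*$ be a $\vt$-line. The set of
$\beta$ such that $\gamma_\beta$ is $\vt$-equivalent to $\gamma^*$ is a countable
union of constructible sets, which are defined over $\Q$ if the data are. If one
of them is dense, then there are a smooth finite \'etale cover $B$ of a dense open
subset of $\Omega$, an algebraic family $(\Theta_\beta)_{\beta\in B}$ of
automorphisms commuting with $\vt$, and a unit $a$ on $B$, such that
\begin{equation}\label{triv}
\Theta_\beta(\gamma_\beta(s))=\gamma^*(a(\beta)s).
\end{equation}
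\end{lem}
\dem A $\vt$-equivalence induces an automorphism of $\C$ commuting with
$s\mapsto\zeta s$, hence a homothety. For each $n$, the tuples
$(\beta,\Theta,\Theta^{-1},a)$ satisfying (\ref{triv}), with $\Theta$ commuting
with $\vt$ and $\Theta^{\pm1}$ of degree at most $n$, form a scheme of finite
type. Take its image in $\Omega$. If this image is dense, the scheme contains a
subvariety which is generically finite and dominant over $\Omega$, and it
suffices to shrink $\Omega$.
\qed
The next lemma is the only information we need on the behaviour of automorphisms
at infinity. It is a version with parameters of Milnor's observation that the
gradients of two nonnegative polynomials do not point in opposite directions
near a common zero \cite[\S 3]{Mil}.

\begin{lem}\label{norms}
Let $(\Theta_\beta)_{\beta\in B}$ be an algebraic family of automorphisms of
$\C^3$. After replacing $B$ by a dense open subset, the following holds. For
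every compact subset of $B$ there is a number $R$ such that, for $\beta$ in this
subset and $|p|\geq R$, both $|p|$ and $|\Theta_\beta(p)|$ have positive
derivative along some real tangent vector of $\C^3$ at $p$.
\end{lem}
\dem We may assume $B$ irreducible. Apply resolution of singularities, over
$\C(B)$, to the closure of the graph of $\Theta$ in
$\mathbb{P}^3\times\mathbb{P}^3$. After shrinking $B$, we get a smooth projective
$B$-scheme containing $B\times\C^3$ as the complement of a relative normal
crossing divisor, to which $p$ and $\Theta_\beta(p)$ extend as morphisms to
$\mathbb{P}^3$. For each of the two morphisms, the preimage of the plane at
infinity is the whole boundary.

At a boundary point, choose coordinates $u_1,u_2,u_3$ along the fibres, centered
at this point, in which the boundary is $u_1\cdots u_j=0$. Each of our two
functions has the form $A\,|u_1|^{-m_1}\cdots|u_j|^{-m_j}$, with $A$ smooth and
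positive and all $m_i>0$. Let $v$ be the real vector field whose flow multiplies
$u_1,\ldots,u_j$ by $e^{-t}$. The logarithmic derivative of the function along
$v$ is $m_1+\cdots+m_j+v(\log A)$. As $v$ vanishes at the chosen point, this is
positive nearby. We conclude by compactness of the boundary over a compact subset
of $B$.
\qed

\section{On the index of a family of lines}\label{index}

Let $U$ be the complement in $\C^3$ of the fixed space of $\vt$. It is simply
connected, and $U\simeq S\times(0,\infty)$ where $S=\{p\in U:|p|=1\}$. Set
$$
Y=\{(p,q)\in U\times\C^3: q\neq p\},\qquad W=\{(p,\kappa p): p\in U,\ \kappa>1\}.
$$
Then $W$ is a closed cooriented submanifold of $Y$, of real codimension $5$.

A {\em tether} at $p\in U$ is a path $h:[0,1]\to\C^3\setminus\{p\}$ from $0$ to
$\vt p$. It is {\em short} if $|h(\tau)|\leq|p|$ for all $\tau$. For instance,
the {\em straight} tether $\tau\mapsto\tau\vt p$ is short. A convex combination
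of short tethers at $p$ is again one, because $p$ is an extreme point of the ball
of radius $|p|$.

Consider a continuous family $h$ of tethers, indexed by a compact oriented
$4$-manifold $M$, which are short over $\partial M$. It defines a map
$(p,h):M\times[0,1]\to Y$ which sends the whole boundary into $Y\setminus W$. We
denote by $J(h)$ its intersection number with $W$, that is, the value of the
pulled back Thom class of $W$ on the fundamental class. It is unchanged by
deformations through families of the same kind.

Now let $(\gamma_\beta)_{\beta\in\Sigma}$ be a smooth family of $\vt$-lines over
a closed oriented surface $\Sigma$. We say that it is {\em admissible} if
$\gamma_\beta$ has constant degree and $x_\beta'(0)\neq0$ for all $\beta$. For
$s\neq 0$, injectivity shows that
\begin{equation}\label{tether}
h_{\beta,s}(\tau)=\gamma_\beta(\tau\zeta s)
\end{equation}
is a tether at $\gamma_\beta(s)\in U$. The norm $|\gamma_\beta(s)|$ increases
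strictly along rays when $|s|$ is small and when $|s|$ is large, uniformly in
$\beta$. So $h_{\beta,s}$ is short for $|s|\leq r_0$ and for $|s|\geq r_1$, if
$r_0$ is small enough and $r_1$ is large enough.

\begin{df}
The {\em index} $\ind(\Sigma)$ of an admissible family is the number $J(h)$ for
the tethers {\rm (\ref{tether})} over $M=\Sigma\times\{r_0\leq|s|\leq r_1\}$.
\end{df}
It does not depend on $r_0,r_1$, and it is multiplied by $m$ when $\Sigma$ is
replaced by a covering of degree $m$.

\begin{prop}\label{vanish}
Assume that {\rm (\ref{triv})} and the conclusion of Lemma \ref{norms} hold over
$B$. Then every admissible family induced by a smooth map $\Sigma\to B$ has index
zero.
\end{prop}
\dem Note that $\Theta_\beta$ fixes $0$ and commutes with $\vt$, so it takes
tethers to tethers. Call a tether $g$ over $\beta$ {\em doubly short} if both $g$
and $\Theta_\beta g$ are short. We proceed in four steps.

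\medskip
{\em Step 1: a family of tethers $g$ indexed by all of $\Sigma\times U$.} Choose
$R$ as in Lemma \ref{norms}. By (\ref{triv}), we may take it so large that both
norms increase along the radial vector $s\gamma_\beta'(s)$ whenever
$|\gamma_\beta(s)|\geq R$. The points $(\beta,\gamma_\beta(s))$ form a closed
submanifold of $\Sigma\times\C^3$. A partition of unity therefore gives a vector
field $v$ on $\Sigma\times\{|p|\geq R\}$, tangent to the second factor, which
increases both norms and is radial along the lines.

If $|\gamma_\beta(s)|=R$, the arc $\tau\mapsto\gamma_\beta(\tau s)$ stays in the
ball of radius $R$. By Tietze's theorem and the convexity of the ball, these arcs
extend to a continuous family of paths in this ball from $0$ to $e$, indexed by
all $(\beta,e)$ with $|e|=R$.

Choose $R'>R$ such that $|\Theta_\beta(q)|<|\Theta_\beta(p)|$ whenever $|q|\leq R$
and $|p|\geq R'$. For $|p|\geq R'$, the trajectory of $v$ through $\vt p$ starts
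at a point $e$ with $|e|=R$. Follow the chosen path from $0$ to $e$, and then
this trajectory up to $\vt p$. Since both norms are $\vt$-invariant, this is a
doubly short tether at $p$. Let $g_{\beta,p}$ be this tether for $|p|\geq R'+1$,
the straight tether for $|p|\leq R'$, and a convex interpolation in between.

The tether $g_{\beta,p}$ is doubly short for large $|p|$. It is also doubly short
for small $|p|$, because $\Theta_\beta$ is close to its linear part there.

\medskip
{\em Step 2: comparison with $h$.} Take $r_0$ small and $r_1$ large, and set
$g'_{\beta,s}=g_{\beta,\gamma_\beta(s)}$ on $M$. For $|s|=r_1$, the tether
$g'_{\beta,s}$ is a reparametrization of $h_{\beta,s}$. For $|s|=r_0$, every
convex combination of $g'_{\beta,s}$ and $h_{\beta,s}$ starts at $0$ and has
velocity $\zeta s\gamma_\beta'(0)+O(r_0^2)$, so that both norms increase along
it. Hence we can deform $h$ on a collar of $\partial M$, through doubly short
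tethers, so that $h=g'$ over $\partial M$. This changes neither $J(h)$ nor
$J(\Theta h)$.

Glue two copies of $M\times[0,1]$ along their boundary. The families $h$ and $g'$
define a map $(p,q)$ from the resulting closed oriented $5$-manifold to $Y$, whose
intersection number with $W$ is $J(h)-J(g')$. This is the coincidence number of
the two maps $(q-p)/|q-p|$ and $p/|p|$ to the sphere $S^5$. The second one factors
through $M$, so it has degree zero. Thus, up to a universal sign, $J(h)-J(g')$ is
the degree of $q-p$ as a map to $\C^3\setminus\{0\}$. In the same way,
$J(\Theta h)-J(\Theta g')$ is the degree of $\Theta_\beta(q)-\Theta_\beta(p)$.

The maps $\lambda^{-1}(\Theta_\beta(\lambda q)-\Theta_\beta(\lambda p))$, for
$0<\lambda\leq1$, deform the latter into $d_0\Theta_\beta(q-p)$ without zeros.
Moreover $(\beta,w)\mapsto d_0\Theta_\beta(w)$ and $(\beta,w)\mapsto w$ induce the
same map $H^5(\C^3\setminus\{0\})\to H^5(\Sigma\times(\C^3\setminus\{0\}))$, as
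one sees by restricting to fixed $\beta$. Therefore
\begin{equation}\label{diff}
J(h)-J(g')=J(\Theta h)-J(\Theta g').
\end{equation}

{\em Step 3: $J(g')=J(\Theta g')=0$.} Let $U_\infty$ be the set of $p\in U$ with
$|p|$ small or large, where $g$ is doubly short. Both numbers are obtained by
evaluating a class of $H^4(\Sigma\times U,\Sigma\times U_\infty)$ on the image of
the fundamental class of $M$ under $(\beta,s)\mapsto(\beta,\gamma_\beta(s))$.
Under the isomorphism
$$
H_4(\Sigma\times U,\Sigma\times U_\infty)\simeq H_3(\Sigma\times S),
$$
this image is the class of
$(\beta,s)\mapsto(\beta,\gamma_\beta(s)/|\gamma_\beta(s)|)$ on
$\Sigma\times\{|s|=r_0\}$. Since $x_\beta'(0)\neq0$, the second component takes
its values in $S\cap\{x\neq0\}$. This set retracts onto a circle, and $S$ is
simply connected. So our map is homotopic to one which factors through $\Sigma$,
and its class in $H_3$ is zero.

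\medskip
{\em Step 4: $J(\Theta h)=0$.} By (\ref{triv}), the original tether
$\Theta_\beta h_{\beta,s}$ depends only on the point $a(\beta)s$ of $\C^*$. The
pulled back Thom class thus comes from $\C^*\times[0,1]$, relative to its boundary
and its two ends. This pair has no cohomology in degree $5$.

\medskip
Equality (\ref{diff}) now gives $J(h)=0$.
\qed

\section{Families acquiring a double point}\label{node}

In this section, $\gamma_{b,\rho}$ denotes a family of polynomial maps
$\C\to\C^3$ whose coefficients are rational in $b$ and polynomial in $\rho$, and
which are $\vt$-lines for $(b,\rho)$ in a dense open subset $\Omega$ of $\C^2$.
We suppose given a point $b_0$ and two nonvanishing holomorphic functions
$s_1,s_2$ near $b_0$, such that $r=s_2/s_1$ satisfies $r(b_0)=\zeta$ and
$r'(b_0)\neq0$. For $b\neq b_0$ close to $b_0$, we assume:
\begin{itemize}
\item[(a)] $\gamma_{b,0}$ has the same degree as the general member, satisfies
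$x'(0)\neq0$ and maps $\C^*$ into $U$;
\item[(b)] the pairs of distinct points with the same image under $\gamma_{b,0}$
are exactly the pairs $\{\omega s_1(b),\omega s_2(b)\}$ with $\omega^d=1$;
\item[(c)] the map $(\rho,s,s')\mapsto\gamma_{b,\rho}(s')-\gamma_{b,\rho}(s)$ has
invertible differential at $(0,s_1(b),s_2(b))$.
\end{itemize}

\begin{prop}\label{criterion}
Under these assumptions, for every $\vt$-line $\gamma^*$, none of the
constructible sets of Lemma \ref{spread} is dense in $\Omega$.
\end{prop}
\dem Otherwise Lemmas \ref{spread} and \ref{norms} give, after shrinking $\Omega$,
a finite \'etale cover $B\to\Omega$ to which Proposition \ref{vanish} applies. Use
$r$ as a local coordinate in place of $b$. Choose a small $\varepsilon>0$ such
that no component of $\C^2\setminus\Omega$, other than $\{\rho=0\}$, meets the
circle $\{|r-\zeta|=\varepsilon,\ \rho=0\}$. For small $\varepsilon'>0$, the torus
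$$
\Sigma=\{|r-\zeta|=\varepsilon,\ |\rho|=\varepsilon'\}
$$
lies in $\Omega$ and carries an admissible family. Its preimage in $B$ has index
zero, hence $\ind(\Sigma)=0$. We are going to compute this index in another way.

Let $\Sigma'$ be the solid torus $\{|r-\zeta|=\varepsilon,\ |\rho|\leq
\varepsilon'\}$. By (a), we can choose $r_0,r_1$ uniformly over $\Sigma'$. On the
compact $6$-manifold
$$
N=\Sigma'\times\{r_0\leq|s|\leq r_1\}\times[0,1],
$$
set $p=\gamma_{b,\rho}(s)$ and $q=\gamma_{b,\rho}(\tau\zeta s)$. If $\varepsilon'$
is small, then $p\in U$ everywhere by (a). Moreover, by (b), (c) and compactness,
$q-p$ vanishes only where $\rho=0$ and
$$
(s,\tau\zeta s)=(\omega s_1,\omega s_2)\quad\mbox{or}\quad(\omega s_2,\omega s_1),
\qquad\omega^d=1.
$$
The first case means that $r=\tau\zeta$. This happens at exactly one point of the
circle $|r-\zeta|=\varepsilon$, and gives $d$ zeros. The second case means that
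$1/r=\tau\zeta$. As $\varepsilon$ is small, this happens only if $\zeta=-1$, and
then gives $d$ more zeros.

All these zeros have the same local degree $\pm1$. Indeed, the map in (c) is
locally biholomorphic. So, up to a universal sign, the local degree is the sign
with which the loop described by $r$, respectively $1/r$, crosses the segment
$[0,\zeta]$. In each case that occurs, this loop is a small circle which turns
once positively around $\zeta$.

Remove small balls around the zeros. On the rest of $N$, the pair $(p,q)$ is a map
to $Y$, so its restriction to the boundary has intersection number zero with $W$.
The faces $\tau=0$, $\tau=1$, $|s|=r_0$ and $|s|=r_1$ do not meet $W$. The face
$|\rho|=\varepsilon'$ contributes $\pm\ind(\Sigma)$. On each small sphere $p$ is
nearly constant, so the contribution is the local degree of $q-p$, up to a
universal sign. Hence $|\ind(\Sigma)|$ equals $d$ if $d\geq3$ and $4$ if $d=2$, a
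contradiction.
\qed

\section{Proof of the first Theorem}\label{pf1}

By Lemma \ref{reflection}, it remains to treat the case $\gcd(k,l,d)=1$. A dense
open subset of $\C^2$ is not covered by countably many curves. So, by Proposition
\ref{criterion}, it suffices to construct one family as in section \ref{node}.

Let $V$ be the affine space of polynomial maps $\gamma=(s,0,0)+O(s^2)$ of degree
at most $n$ which satisfy $\gamma(\zeta s)=\vt\gamma(s)$. Each component of such a
map is a power of $s$ times a polynomial in $s^d$. We take $n$ so large that the
values and first derivatives of $\gamma$ can be prescribed at any four nonzero
points with distinct $d$-th powers. For $r\neq0$ with $r^d\neq1$, let $V_r$ be the
affine subspace of $V$ defined by $\gamma(1)=\gamma(r)$.

\begin{lem}\label{general}
A general element of $V$ is a $\vt$-line. A general element of $V_r$ has maximal
degree and maps $\C^*$ into $U$, its derivatives at $1$ and $r$ are independent,
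and its only double points are the pairs $\{\omega,\omega r\}$ with $\omega^d=1$.
\end{lem}
\dem We count conditions, in $V$ and in $V_r$. For fixed $s\neq0$, the value
$\gamma(s)$ is arbitrary. That it be fixed by a nontrivial power of $\vt$ is a
condition of codimension at least $2$, and $s$ has one parameter. So this does not
happen for general $\gamma$. In particular $\gamma(\C^*)\subset U$, and a double
point $\{s,s'\}$ satisfies $ss'\neq0$ and $s^d\neq s'^d$.

For such a pair, the equation $\gamma(s)=\gamma(s')$ has codimension $3$, except
in $V_r$ when $\{s^d,s'^d\}=\{1,r^d\}$. The pair has two parameters, so only the
exceptional pairs can occur for general $\gamma$. Among them, $\{\omega,\omega'r\}$
is a double point only if $\omega=\omega'$, since $\gamma(1)$ has trivial
stabilizer.

Likewise, the equation $\gamma'(s)=0$ has codimension $3$ in $V$, so a general
element of $V$ is an injective immersion, hence a line. The assertions on the
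degree and on $\gamma'(1),\gamma'(r)$ follow from interpolation.
\qed

{\it Proof of Theorem \ref{first}}: The spaces $V_r$ form an affine bundle over an
open subset of the $r$-line. The properties listed in Lemma \ref{general} are
constructible, so they hold on a dense open subset of its total space. Choose a
rational section $r\mapsto\gamma_r$ which meets this subset at some $r=r^*$. Next,
choose a general $\gamma\in V$ and set $\delta=\gamma-\gamma_{r^*}$. Then $\gamma$
lies in an open subset of $V$ consisting of $\vt$-lines, and the vectors
$\gamma_{r^*}'(1)$, $\gamma_{r^*}'(r^*)$ and $\delta(r^*)-\delta(1)$ are
independent.

Put $\gamma_{b,\rho}=\gamma_b+\rho\delta$, $b_0=\zeta$, $s_1=1$ and $s_2=b$. The
general member of this family is a $\vt$-line, and (a), (b), (c) hold for all but
finitely many $b$.
\qed

\section{On a commutation rule in the plane}\label{rule}

Let $F=\C(x)$, and let $s$ be a root of $s^3-s=x$. For an $F$-algebra $A$, denote
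by $H(A)$ the group of automorphisms of the plane over $A$, with coordinates
$(y,z)$, which fix the point $(s^2,s)$ with values in $A\otimes_FF(s)$. Let $H^0$
be the set of elements $\nu(1)$, where $\nu\in H(F[t])$ and $\nu(0)=\id$. It is a
normal subgroup of $H(F)$.

For $a\in\C$, set
$$
y_a=y+az,\qquad \ell_a=(a^3-a-x)z+y_a^2-(1+a^2)y_a-2ax.
$$
Then $(y_a,\ell_a)$ is a system of coordinates over $F$, and a direct computation
shows that $\ell_a(s^2,s)=0$. For a unit $f$ of $A$, let $T_a(f)\in H(A)$ be the
automorphism given in these coordinates by $(y_a,f\ell_a)$. It fixes $y_a$, and
\begin{equation}\label{Ta}
z\circ T_a(f)=z+\frac{f-1}{a^3-a-x}\,\ell_a .
\end{equation}
Clearly $T_a(fg)=T_a(f)T_a(g)$. The following rule is modelled on the Steinberg
relation in algebraic $K$-theory. The cancellation of poles in its proof is the
one behind Nagata's automorphism \cite{Nag}.

\begin{lem}\label{steinberg}
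Let $a,b\in\C$. For every $f\in F\setminus\{0,1\}$, the elements $T_a(f)$ and
$T_b(1-f)$ commute modulo $H^0$. For every $u\in\C^*$, so do $T_a(u)$ and $T_b(u)$.
\end{lem}
\dem Let $O$ be the local ring of $F[t]$ at $\pi=t$ or $\pi=1-t$, and let
$g\in H(O)$ be congruent to the identity modulo $\pi$. In the coordinates
$(Y,L)=(y_a,\ell_a)$, write $g=(Y+\pi g_1,L+\pi g_2)$. Then
$$
T_a(\pi)^{-1}g\,T_a(\pi)=\bigl(Y+\pi g_1(Y,\pi L),\;L+g_2(Y,\pi L)\bigr).
$$
The same applies to $g^{-1}$. So this conjugate belongs to $H(O)$, and its
reduction modulo $\pi$ is a shear $(Y,L+P(Y))$ in $H(F)$. Such a shear belongs to
$H^0$, as $(Y,L+tP(Y))$ shows.

Now consider
$$
C(t)=T_a(t)^{-1}\,T_b(1-t)^{-1}\,T_a(t)\,T_b(1-t).
$$
Applying the above at $t=0$ with $g=T_b(1-t)^{-1}$, and at $t=1$ with $g=T_a(t)$
and $b$ in place of $a$, we find that $C\in H(F[t])$ and $C(0)\in H^0$. The
element $C(ft)C(0)^{-1}$ of $H(F[t])$ then shows that $C(f)\in H^0$.

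It follows that $T_a(f)$ commutes modulo $H^0$ with $T_b(1-f)$ and with
$T_b(1-1/f)$, hence with their quotient $T_b(-f)$. So $T_a(f^2)$ commutes with
$T_b(f^2)$, and every $u\in\C^*$ is the square of some $f\neq0,1$.
\qed

\section{Proof of the second Theorem}\label{pf2}

We set $\xi=b^3-b$. With $x=s^3-s$, the last two components of $\gamma_{b,c}$
satisfy
\begin{equation}\label{factor}
z(s)+y(s)=(x+c)(s^2+bs),\qquad z(s)-y(s)=(x-c)(s^2-bs).
\end{equation}

\subsection{The assertion (i)}

We say that a plane automorphism over $F$ is {\em regular} at $x_0\in\C$ if
neither it nor its inverse has a coefficient with a pole at $x_0$. Put
$$
f_1=\frac{c-x}{c-\xi},\qquad f_2=\frac{c+x}{c-\xi},\qquad u=f_1+f_2\in\C^*,
$$
and let $D$ be the linear automorphism $(f_2\,y_b,\;f_1\,y_{-b})$. Write $S=T_b$
and $T=T_{-b}$, and consider the following elements of $H(F)$:
$$
\begin{array}{lllll}
g&=&S(u/f_1)\,T(1/f_2)\,S(1/u)&=&S(u/f_1)\,T(u/f_2)\,T(1/u)\,S(1/u),\\[2pt]
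g'&=&T(u/f_2)\,S(1/f_1)\,T(1/u)&=&T(u/f_2)\,S(u/f_1)\,S(1/u)\,T(1/u).
\end{array}
$$
Since $f_1/u+f_2/u=1$, Lemma \ref{steinberg} gives $g'=g\,\nu(1)$ for some
$\nu\in H(F[t])$ with $\nu(0)=\id$.

We claim that $Dg$ is regular outside $E=\{-c,\xi\}$. Outside $x=\xi$, the pair
$(y_b,\ell_b)$ is a regular system of coordinates, so $S(u)$ is regular. We have
$y_{-b}=P(y_b)-2b\ell_b/(\xi-x)$, where the coefficients of the polynomial $P$
have poles only at $\xi$. Hence
$$
D\,S(1/f_1)=\Bigl(f_2\,y_b,\;\;f_1P(y_b)-\frac{2b}{\xi-x}\,\ell_b\Bigr)
$$
is regular outside $E$. Finally, as $f_2(-\xi)=1$, formula (\ref{Ta}) shows that
$T(1/f_2)$ is regular outside $x=-c$. This proves the claim. Symmetrically, $Dg'$
is regular outside $\{c,-\xi\}$. By our assumption on $b$ and $c$, this set is
disjoint from $E$.

We patch $Dg$ and $Dg'$ by Quillen's method \cite{Qui}, in the form used for
automorphisms in \cite{BCW}. Let $E'$ be the finite set of points outside $E$
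where a coefficient of $\nu$ or $\nu^{-1}$ has a pole. Choose $\varphi\in\C[x]$
such that $\varphi-1$ vanishes to order $m$ on $E$ and $\varphi$ vanishes to order
$m$ on $E'$, and set
$$
\Phi=Dg\,\nu(\varphi)=Dg'\,\nu(1)^{-1}\nu(\varphi).
$$
The automorphism $\nu(t)$ is congruent to the identity modulo $t$, and
$\nu(1)^{-1}\nu(t)$ is congruent to the identity modulo $t-1$. So, for large $m$,
the first expression for $\Phi$ is regular outside $E$ and the second is regular on
$E$. Thus $\Phi$ is an automorphism over $\C[x]$, and
$$
\Phi(s^2,s)=D(s^2,s)=\bigl(f_2\,(s^2+bs),\;f_1\,(s^2-bs)\bigr).
$$
By (\ref{factor}), the map $\gamma_{b,c}$ is the image of $(s^3-s,s^2,s)$ under the
automorphism $(x,\Phi)$ of $\C^3$, followed by a linear one. Hence it is a
rectifiable line, and it clearly satisfies $\gamma_{b,c}(-s)=\vt\gamma_{b,c}(s)$.

\subsection{The assertions (ii) and (iii)}

We check the assumptions of section \ref{node}, with $\rho=c-\xi$, $b_0=0$ and
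$$
s_1=\frac{-b+\sqrt{4-3b^2}}{2},\qquad s_2=\frac{-b-\sqrt{4-3b^2}}{2}.
$$
We have $s_2/s_1=-1-b+O(b^2)$, as required. Let $b\neq0$ be small and $\rho=0$, so
that $c=\xi\neq0$. The degree is always $5$, and $x'(0)=-1$. If $s\neq0$ and
$x(s)=0$, then $s=\pm1$ and $z(s)=\pm bc\neq0$. This gives (a).

If $s\neq s'$ and $x(s)=x(s')$, then $s^2+ss'+s'^2=1$, and the common value is
$x=\sigma^3-\sigma$ with $\sigma=-s-s'$. By (\ref{factor}), the two remaining
equations for a double point are
$$
(x+c)(b-\sigma)=0,\qquad(x-c)(b+\sigma)=0.
$$
Since $bc\neq0$, their solutions are $(\sigma,x)=\pm(b,c)$. For $\rho=0$, these are
the pairs $\pm\{s_1,s_2\}$, which gives (b). Near $(0,s_1,s_2)$, the three
equations generate the same ideal as $s^2+ss'+s'^2-1$, $s+s'+b$ and $\rho$. The
differentials of these functions are independent because $s_1\neq s_2$, which gives
(c).

So Proposition \ref{criterion} applies. When $\gamma^*$ is the $x$-axis, the sets
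of Lemma \ref{spread} are defined over $\Q$ and are not dense. They contain no
point with algebraically independent coordinates, and (ii) follows.

For any $\gamma^*$, the parameters of the lines $\vt$-equivalent to $\gamma^*$ lie
on countably many curves. If there were fewer than continuum many classes, then
$\C^2$ would be covered by fewer than continuum many irreducible curves. This is
impossible, since a straight line which is not one of them meets each of them in a
finite set. This proves (iii).
\qed

\section{Proof of the Corollary}\label{pfcor}

{\it Proof of Corollary \ref{thecor}}: Let $\vt=(-x,y,-z)$. By Theorem
\ref{second}, there are continuum many rectifiable $\vt$-lines $\gamma$ which are
pairwise not $\vt$-equivalent. For each of them, choose an automorphism
$\Psi_\gamma=(w,f,g)$ taking its image to the first coordinate axis.

The involution $\Psi_\gamma\vt\Psi_\gamma^{-1}$ preserves this axis. If an
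automorphism $\Lambda$ preserving the axis conjugates it to the involution attached
to another line $\tilde\gamma$, then $\Psi_{\tilde\gamma}^{-1}\Lambda\Psi_\gamma$
is a $\vt$-equivalence between the two lines. This proves (i).

For (ii), let $I=(f,g)$ be the ideal of the image of $\gamma$, and consider the
extended Rees algebra
$$
A=\C[x,y,z][t,\,t^{-1}I]=\C[t,\,w,\,t^{-1}f,\,t^{-1}g],
$$
graded by the degree in $t$. It is a polynomial ring in four homogeneous variables,
of degrees $1,0,-1,-1$. Since $\vt$ preserves $I$, it extends to a graded involution
of $A$ fixing $t$. We thus get an action of $\Z/2\Z\times\C^*$ on $\C^4$ which
extends the given linear action of $\C^*$. From this action one recovers the ring
$A_0=\C[x,y,z]$, its involution $\vt$ and the ideal $A_1A_{-1}=I$. Hence distinct
lines of our collection give nonisomorphic actions. Only finitely many
representations of $\Z/2\Z\times\C^*$ have the weights $(1,0,-1,-1)$, so all but
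finitely many of these actions are nonlinearizable.
\qed

\end{document}
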